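\documentclass[12pt,reqno]{amsart}
\usepackage{mathtools,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\ncal}{\mathcal{N}}
\newcommand{\gcal}{\mathcal{G}}
\newcommand{\fcal}{\mathcal{F}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\dbar}{\bar\partial}
\newcommand{\tz}{\tilde\zeta}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator*{\avg}{avg}
\DeclareMathOperator{\cro}{cr}
\newtheorem{theo}{\sc Theorem}[section]
\newtheorem{defn}[theo]{\sc Definition}
\newtheorem{lem}[theo]{\sc Lemma}
\newtheorem{prop}[theo]{\sc Proposition}
\newtheorem{rem}[theo]{\sc Remark}
\newtheorem{maintheo}{\sc Theorem}

\title[Superlinear growth of critical points]{Superlinear growth of critical points of eigenfunctions on negatively curved surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

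\begin{document}

\begin{abstract}
Let $(M,g)$ be a compact, negatively curved surface without boundary. We prove that there is $\delta>0$ such that every real Laplace eigenfunction of large frequency $\lambda$ has at least $\lambda^{1+\delta}$ local extrema. In fact one of its excursion sets has Euler characteristic at least $\lambda^{1+\delta}$. No subsequence is discarded, and no symmetry or analyticity is assumed. On general surfaces the order $\lambda$ cannot be improved; the gain of a power comes from the hyperbolicity of the geodesic flow.
\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a compact, connected, smooth Riemannian surface without boundary, and let $u$ be a real eigenfunction:
\[
(\Delta+\lambda^2)u=0,\qquad \|u\|_{L^2}=1,\qquad h:=\lambda^{-1}.
\]
In negative curvature the chaotic geodesic flow is expected to govern the geometry of $u$. In the complex domain this is a theorem. For analytic metrics, Zelditch \cite{Z07} found the limit distribution of the complex zeros along a density one subsequence, and Chang--Zelditch \cite{CZ} studied it on balls of radius $(\log\lambda)^{-\alpha}$. However, complex zeros bound real zeros only from above. Zelditch \cite{Z09} proposed that ergodicity should also force many real zeros and critical points. For negatively curved surfaces with a reflection symmetry, a growing number of nodal domains was obtained along a density one subsequence in \cite{JZ}, and a logarithmic rate in \cite{Z16}. As in \cite{CZ}, the logarithm comes from the Ehrenfest time.

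The growth of the number of critical points is Problem 76 of Yau \cite{Y}. Jakobson--Nadirashvili \cite{JN} showed that this number can stay bounded on a torus. Very recently Gu--Yau \cite{GY} proved that it tends to infinity on every other closed orientable surface, and the lower bound $c\lambda$ was proved in \cite{CP} on every closed surface other than the torus. The linear order is optimal in that generality: the spherical harmonic $\operatorname{Re}(x_1+ix_2)^k$, $k\ge2$, has only $2k+2$ critical points. Thus these results do not distinguish chaotic from integrable dynamics. We show that chaos forces polynomially more critical points, for every eigenfunction. Put
\[
\ncal(u):=\sup\big\{\chi(\{|u|\ge s\}) : s>0 \text{ a regular value of } |u|\big\}.
\]
Each component of $\{|u|\ge s\}$ has Euler characteristic at most one and contains a local extremum of $u$.

\begin{maintheo}\label{MAIN}
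Suppose that $(M,g)$ is negatively curved, or more generally has Anosov geodesic flow. There are $\delta>0$ and $\lambda_0$ such that every real eigenfunction of frequency $\lambda\ge\lambda_0$ satisfies
\[
\ncal(u)>\lambda^{1+\delta}.
\]
In particular, $u$ has at least $\lambda^{1+\delta}$ local extrema, and some level set $\{|u|=s\}$ has at least $\lambda^{1+\delta}$ components.
\end{maintheo}

The analytic input is a description, on polynomially shrinking discs, of eigenfunctions for which $\ncal$ is small. To state it, fix finitely many isothermal charts $g=e^{2\phi}|dz|^2$ and set
\[
p:=h|\nabla u|_g,\qquad P:=u^2+p^2,\qquad \zeta:=\partial u/\dbar u=e^{-2i\vartheta},
\]
where $\vartheta$ is the angle of $\nabla u$. For a plane wave $P\zeta$ is constant: $P$ is the squared amplitude and $\zeta$ records the direction. We write $D(x,r)$ for a coordinate disc and $\avg$ for a mean value.

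\begin{maintheo}\label{PLANE}
For every $(M,g)$ there is $b\in(0,1)$ with the following property. Let $\delta>0$, let $\lambda$ be large, and suppose that $\ncal(u)\le\lambda^{1+\delta}$. If $\lambda^{-1/2}\le r\le\lambda^{-10\delta}$, then in each chart
\[
\min_{c\in\C}\ \avg_{D(x,r)}|P\zeta-c|\le r^b
\]
for all $x$ outside a set of area at most $r^b$.
\end{maintheo}

\begin{rem}
The function $P$ is classical in maximum principles \cite{Sp} and was used for nodal sets by Dong \cite{D}. We claim no novelty for the identity in Proposition \ref{GB}. Growth up to the linear rate is the subject of \cite{GY,CP}; here we need local estimates with a power saving. Our use of a family of conservation laws follows the entropy method for the eikonal equation \cite{DKMO,JOP}. Section \ref{NONC} adapts Anantharaman's argument \cite{A} to polynomial scales.
\end{rem}

\subsection{Outline of proof}
A Gauss--Bonnet formula shows that $\ncal(u)$ controls a singular Dirichlet energy of $P$. On a disc where this energy is small compared with $\lambda$ times the radius, $P^{-2}\bar\zeta$ is nearly holomorphic. This gives Theorem \ref{PLANE}.

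Suppose now that $\ncal(u)\le\lambda^{1+\delta}$. We approximate the microlocal lift of $u$ by an exactly invariant measure $\nu$. Few discs have large energy, and by hyperbolic dispersion they cannot carry all the mass. So there is a disc on which $u$ is close to a plane wave of substantial amplitude. In that disc most geodesics of $\nu$ are crossed by almost no others. The mass between two of them is therefore conserved, and since the amplitude is locally constant, a subfamily of them forms a nearly smooth wave front. The Anosov flow spreads this front over a substantial volume of the unit tangent bundle. This contradicts Theorem \ref{PLANE}, which allows only one direction over most points.

\subsection{Scope of the result}
The exponent $\delta$ is small and we do not compute it. The random wave model predicts $\ncal(u)\asymp\lambda^2$ (see \cite{CMW}), which we do not reach. The level $s$ is positive and depends on $u$, so Theorem \ref{MAIN} does not count nodal domains.

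\section{Background}

\subsection{Conventions}
Passing to the orientation cover doubles Euler characteristics, so we assume that $M$ is oriented. We scale $g$ so that its injectivity radius exceeds $4$. Discs and squares are Euclidean and lie well inside one of the charts, and $kD$ is the concentric dilate of $D$. Throughout, $\lambda$ is large. We have $\int P\,dA=2$ and $P\le C\lambda^2$. The critical set of $u$ has measure zero by unique continuation. Interior elliptic estimates give
\begin{equation}\label{ELL}
h^j|\nabla^ju(x)|\le C_j\sup_{D(x,h)}|u|.
\end{equation}

\begin{lem}\label{REL}
Let $I(\varrho)=\int_{D(x,\varrho)}P\,dA$. For $h\le\varrho\le\rho\le c$,
\[
I(\varrho)\le C\varrho\int_{\partial D(x,\varrho)}P,\qquad \frac{I(\varrho)}{\varrho}\le C\,\frac{I(\rho)}{\rho}.
\]
\end{lem}

\begin{proof}
Put $V=e^{2\phi}$ and $D=D(x,\varrho)$, and use Euclidean derivatives and measures. The identities of Rellich and Green read
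\begin{gather*}
\int_D\big(2V+(z-x)\cdot\nabla V\big)u^2=\varrho\int_{\partial D}(Vu^2+h^2u_n^2-h^2u_\tau^2)\le\varrho I'(\varrho),\\
I(\varrho)=2\int_DVu^2+h^2\int_{\partial D}uu_n .
\end{gather*}
Hence $I\le(\varrho+C\varrho^2+Ch)I'$, which gives both claims.
\end{proof}

\subsection{Anosov geodesic flows}
Let $\pi\colon SM\to M$ be the unit tangent bundle, identified with $S^*M$, and let $G^t$ be the geodesic flow. In the Anosov case we use three known results.

\begin{enumerate}
\item[(F1)] The strong stable and unstable bundles are $C^1$ \cite{HK}.
\item[(F2)] There is $\alpha>0$ with the following property \cite{LT}. For real $a\in C^1(SM)$, let $m(a)$ be the maximum of $\int a$ over invariant probability measures. Then there is $V$ with $\|V\|_{C^\alpha}\le C\|a\|_{C^1}$ and
\[
\int_0^1a\circ G^t\,dt\le m(a)+V\circ G^1-V.
\]
\item[(F3)] Let $U=e^{ih\Delta/2}$. There are $d_0,\beta,C_0>0$ with the following property \cite[Theorem 1.3.3]{A} (see also \cite{AN}). Fix $k>0$ and a smooth partition of unity $\{\chi_i\}$ on $M$ whose supports have diameter at most $d_0$. For $\lambda$ large and $n\le k\log\lambda$,
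\[
\|U\chi_{i_{n-1}}\cdots U\chi_{i_0}u\|\le h^{-C_0}e^{-\beta n}.
\]
\end{enumerate}

\subsection{An invariant measure attached to $u$}
We refer to \cite{Zw} for semiclassical quantization. The flip is the map $\xi\mapsto-\xi$.

\begin{lem}\label{INV}
In the Anosov case there are $c_*>0$ and $N$ such that, for every $u$, some flow- and flip-invariant probability measure $\nu$ on $SM$ satisfies
\[
\Big|\langle\Op_h(a)u,u\rangle-\int a\,d\nu\Big|\le Ch^{c_*}\|a\|_{C^N},\qquad a\in C_c^\infty(\{|\xi|<2\}).
\]
\end{lem}

\begin{proof}
Extend real functions $a$ on $SM$ in a fixed way and put $W(a)=\operatorname{Re}\langle\Op_h(a)u,u\rangle$. Up to errors $O(h\|a\|_{C^N})$, the functional $W$ is independent of the extension, normalized, positive, and invariant under the flip and under $G^t$, $|t|\le1$. Let $\|a\|_{C^N}\le1$. Smooth the function $V$ of (F2) at scale $h^{1/2N}$ and apply $W$. This gives $W(a)\le m(a)+Ch^{c_*}$. By the minimax theorem, a single invariant $\nu$ satisfies $W(a)-\int a\,d\nu\le Ch^{c_*}$ for all such $a$. Apply this to $\pm a$ and symmetrize $\nu$.
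\end{proof}

Since $P-2u^2=\frac12h^2\Delta(u^2)$, it follows that for functions $\psi$ and symmetric $2$-tensors $S$ on $M$,
\begin{equation}\label{LINK}
\int\psi\,d\nu\approx\frac12\int\psi P\,dA,\qquad \int S(\xi,\xi)\,d\nu\approx h^2\int S(\nabla u,\nabla u)\,dA .
\end{equation}
The errors are $Ch^{c_*}$ times the $C^N$ norm of $\psi$ or $S$.

\section{The Euler characteristic of excursion sets}

On $\{p>0\}$ let $(e_1,e_2)$ be the oriented orthonormal frame with $e_1=\nabla u/|\nabla u|$, and let $\omega=\langle\nabla e_1,e_2\rangle$. Then $d\omega=-K_g\,dA$ and $\omega(e_i)=u_{i2}/|\nabla u|$, where $u_{ij}$ is the Hessian. The eigenvalue equation gives
\[
dP(e_1)=-2h^2|\nabla u|u_{22},\qquad dP(e_2)=2h^2|\nabla u|u_{12}.
\]
That is,
\begin{equation}\label{CR}
dP=2p^2*\omega,\qquad \omega\wedge dP=\frac{|\nabla P|^2}{2p^2}\,dA .
\end{equation}

\begin{prop}\label{GB}
If $t>0$ is a regular value of $P$, then it is a regular value of $u^2$, and
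\[
2\pi\chi(\{u^2\ge t\})=\int_{\{P\ge t\}}K_g\,dA+\int_{\{P=t\}}\frac{|\nabla P|}{2p^2}\,ds .
\]
\end{prop}

\begin{proof}
At a critical point of $u$ we have $dP=0$ and $P=u^2$. So $t$ is a regular value of $u^2$, the set $\Omega_1=\{u^2\ge t\}$ lies in the interior of $\Omega_2=\{P\ge t\}$, and $\omega$ is smooth on the closure of $\Omega_2\setminus\Omega_1$. On $\partial\Omega_1$ the vector $e_1$ is normal, so $\omega=k_g\,ds$ there. On $\partial\Omega_2$, \eqref{CR} gives $\omega=|\nabla P|\,ds/2p^2$. Apply Stokes' theorem on $\Omega_2\setminus\Omega_1$ and Gauss--Bonnet on $\Omega_1$.
\end{proof}

Let $A$ be a large constant, to be fixed after Lemma \ref{HOL}. Define the \emph{energy measure}
\[
d\mu:=h\,\frac{|\nabla P|^2}{2p^2P}\,\mathbf 1_{\{h^A\le P\le h^{-A},\ p>0\}}\,dA .
\]
By Sard's theorem, the coarea formula and Proposition \ref{GB},
\begin{equation}\label{TOTAL}
\mu(M)\le CAh(\ncal(u)+1)\log\lambda .
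\end{equation}
In particular $\mu(M)\le\lambda^{2\delta}$ if $\ncal(u)\le\lambda^{1+\delta}$.

\begin{lem}\label{FAT}
Let $u(x)^2\ge16\ell$, where $h^{A}\le\ell\le h^{1-A}$, and let $D=D(x,\varrho)$ with $h\le\varrho\le Ch$. Then $|\{P\le2\ell\}\cap D|\le C'h\,\mu(D)$.
\end{lem}

\begin{proof}
Say $u(x)>0$. Let $\Omega$ be the component of $\{u>2\sqrt\ell\}$ containing $x$, and let $m=\sup_\Omega u\ge4\sqrt\ell$. If $\Omega\subset D(x,ch)$, the maximum principle gives $m\le2\sqrt\ell+Cc^2m$, which is false for small $c$. So $P\ge4\ell$ on a continuum in $D$ of diameter at least $ch$. The function $\min(1,(4\ell-P)_+/2\ell)$ vanishes on this continuum and equals $1$ on $\{P\le2\ell\}$. Its Dirichlet integral over $D$ is at most $C\mu(D)/h$. Poincar\'e's inequality proves the claim.
\end{proof}

\section{Small-scale plane waves: Proof of Theorem \ref{PLANE}}

Fix a large constant $C_1$. A disc $B$ of radius $\rho$ is \emph{$\epsilon$-quiet} if $C_1h\le\rho\le\epsilon$ and $\mu(B)\le\epsilon\rho$. Here $\epsilon$ is small. To \emph{normalize $B$ at level $t$} is to rescale $B$ to the unit disc $\D$ and to replace $u$ by $u/\sqrt t$. The constants in Lemmas \ref{LAWS} and \ref{HOL} do not depend on $A$.

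\subsection{Approximate conservation laws}

\begin{lem}\label{LAWS}
Let $B$ be $\epsilon$-quiet and normalized at a level $t\in[h^{A-2},h^{2-A}]$. Let $2\le L\le\lambda^{1/2}$, and let $F=F(P)$ satisfy $\|F\|_{C^3}\le L$ and $\operatorname{supp}F'\subset[1/L,L]$. Then, in $H^{-1}(\frac9{10}\D)$,
\begin{equation}\label{LAW1}
\big\|\dbar(PF'\zeta)-\partial(PF'-2F)\big\|\le L^C\epsilon^{1/4}.
\end{equation}
If also $\operatorname{supp}F\subset[1/L,L]$, then
\begin{equation}\label{LAW2}
\big\|\dbar\big((4F-PF')\bar\zeta\big)+\partial\big((2F+PF')\bar\zeta^2\big)\big\|\le L^C\epsilon^{1/4}.
\end{equation}
\end{lem}

\begin{proof}
\emph{Step 1: identities.} Work first in the original coordinate, and put
\[
q=4h^2e^{-2\phi}\big((\partial u)^2-u\,\partial^2u\big).
\]
From $4h^2e^{-2\phi}\partial\dbar u=-u$ we get $\partial P=u\,\partial u+4h^2e^{-2\phi}\dbar u\,\partial^2u-2p^2\partial\phi$, and then
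\begin{equation}\label{Q}
|\dbar q+\partial P|\le C(|q|+P),\qquad |q-P\zeta|\le Ch|u|\Big(p+\frac{|\nabla P|}{p}\Big).
\end{equation}
Let $\alpha=\arcsin(u/\sqrt P)$, a bounded function. Then $d\alpha\wedge dP=p^{-1}du\wedge dP$, so
\[
(\zeta\dbar P-\partial P)\,dx\wedge dy=ih\,e^{-\phi-i\vartheta}\,d\alpha\wedge dP .
\]
Multiply by a Lipschitz function $X$ with compact support in $\{P>0\}$ and integrate by parts. Since $d\vartheta=\omega+O(1)$, \eqref{CR} gives
\begin{equation}\label{RIDGE}
\Big|\int X(\zeta\dbar P-\partial P)\Big|\le Ch\int\Big((|X|+|\nabla X|)|\nabla P|+|X|\frac{|\nabla P|^2}{p^2}\Big).
\end{equation}
The critical set contributes nothing. Indeed, for fixed $u$ we have $|\nabla P|\le C_up$, so a cutoff to $\{p>\tau\}$ costs $O(|\{0<p<2\tau\}|)$, which tends to zero with $\tau$.

\emph{Step 2: regularizing $\zeta$.} Now normalize, and put $\hbar=h/\rho$. Then \eqref{RIDGE} holds with $\hbar$ in place of $h$, the first bound in \eqref{Q} gains a factor $\rho\le\epsilon$, and
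\[
\int_{\{1/2L\le P\le2L\}}\frac{|\nabla P|^2}{p^2}\le CL\,\frac{\epsilon}{\hbar}.
\]
Let $\psi$ be $\hbar^{-1}$-Lipschitz, equal to $0$ within distance $\hbar$ of $\{u^2\ge16L\}$, and equal to $1$ beyond distance $2\hbar$. By \eqref{ELL}, $|q|\le CL$ on its support. By Lemma \ref{FAT} and a covering, the part of $\{P\le2L\}\cap\frac{19}{20}\D$ within distance $2\hbar$ of $\{u^2\ge16L\}$ has area at most $C\hbar\epsilon$.

Put $\tz=\psi\,\chi(P)\,q$, where $\chi(P)=1/P$ near $[1/L,L]$ and $\chi$ is supported in $[1/2L,2L]$. By \eqref{Q}, $\|\dbar\tz\|_2^2\le L^C\epsilon/\hbar$ on $\frac{19}{20}\D$. On $\frac9{10}\D$ define
\[
\|X\|_*=\|X\|_\infty+\hbar^{1/2}\|\nabla X\|_2 .
\]
The interior estimate for $\dbar$ and the second bound in \eqref{Q} give
\begin{equation}\label{PROXY}
\|\tz\|_*\le L^C,\qquad \|\tz-\zeta\|_{L^2(\{1/L\le P\le L\})}\le L^C(\hbar\epsilon)^{1/2}.
\end{equation}

\emph{Step 3: calculus.} Write $R\equiv0$ if $|\langle R,X\rangle|\le L^C\epsilon^{1/2}\|X\|_*$ for all Lipschitz $X$ with compact support in $\frac9{10}\D$. This holds if $\|R\|_1\le L^C\epsilon^{1/2}$. It is preserved under multiplication by any $Y$ with $\|Y\|_*\le L^C$. For such $Y$, if $\|v\|_2\le L^C(\hbar\epsilon)^{1/2}$, then $\nabla v\equiv0$ and $v\nabla Y\equiv0$.

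Let $f=f(P)$ be supported in $[1/L,L]$ with $\|f\|_{C^1}\le L^C$, so that $\|f(P)\|_*\le L^C$. Then
\[
f\tz\,\dbar P\equiv f\,\partial P,\qquad f\,\dbar(P\tz)\equiv-f\,\partial P,\qquad f\,\partial|\tz|^2\equiv0 .
\]
The first relation follows from \eqref{RIDGE} and \eqref{PROXY}. For the second, note that on the support of $f$,
\[
\dbar(P\tz)+\partial P=q\,\dbar\psi+(1-\psi)\partial P+O(L\epsilon),
\]
and the right side has $L^1$ norm at most $L^C\epsilon$ there. The third follows from \eqref{PROXY} by moving $f$ inside the derivative of $|\tz|^2-1$. The first two relations give the left formula below, and the third then gives the right one:
\[
f\,\dbar\tz\equiv-2f\tz\,\frac{\dbar P}{P},\qquad f\,\partial\tz\equiv2f\tz\,\frac{\partial P}{P}.
\]
By \eqref{PROXY} we may replace $\zeta$ by $\tz$ under a derivative. For $f$ with $\|f\|_{C^2}\le L^C$ and the same support, the product rule therefore yields
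\begin{gather*}
\dbar(f\zeta)\equiv(f'-2f/P)\,\partial P,\\
\dbar(f\bar\zeta)\equiv(f'+2f/P)\,\overline{\tz}\,\dbar P,\qquad \partial(f\bar\zeta^2)\equiv(f'-4f/P)\,\overline{\tz}\,\dbar P .
\end{gather*}
Substitution shows that the expressions $R$ inside the norms in \eqref{LAW1} and \eqref{LAW2} satisfy $R\equiv0$.

Finally, let $\|X\|_{H^1_0}\le1$, and let $X_T$ be $X$ truncated at modulus $T\ge1$. Then $\|X_T\|_*\le2T$ and $\|\nabla(X-X_T)\|_1\le C/T$. Since $R$ is a sum of derivatives of functions bounded by $L^C$, we get $|\langle R,X\rangle|\le L^C(\epsilon^{1/2}T+1/T)$. Take $T=\epsilon^{-1/4}$.
\end{proof}

\subsection{A lower bound and a holomorphic approximation}

\begin{lem}\label{HOL}
There are $a,c_0\in(0,1)$ with the following property. Let $B$ be $\epsilon$-quiet and normalized at a level $t\in[h^{A-3},h^{3-A}]$, and suppose that $|\{P\ge1\}\cap\frac12\D|\ge10^{-3}|\D|$. Then
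\[
|\{P<c_0\}\cap\tfrac12\D|\le\epsilon^{2a},
\]
and there is a holomorphic function $f$ on $\frac12\D$ with
\[
\big\|P^{-2}\bar\zeta\,\mathbf 1_{\{P\ge c_0\}}-f\big\|_{L^2(\frac12\D)}\le\epsilon^a .
\]
\end{lem}

\begin{proof}
Let $F$ be nonincreasing with values in $[0,1]$, and put $v_1=PF'\zeta$ and $v_2=PF'-2F$. Then $v_2$ is real and $|v_2|^2-|v_1|^2\ge4F^2$.

First take $F=1$ on $[0,e^{-R}]$, $F=0$ on $[1,\infty)$, and $|PF'|\le2/R$. By \eqref{LAW1} and the inequality $\|v-\avg v\|_2\le C\|\nabla v\|_{H^{-1}}$,
\[
\|v_2-\avg v_2\|_{L^2(\frac9{10}\D)}\le C/R+C_R\,\epsilon^{1/4}.
\]
Now $v_2=0$ on $\{P\ge1\}$ and $v_2=-2$ on $\{P\le e^{-R}\}$. So the latter set has arbitrarily small area in $\frac9{10}\D$, once $R$ is large and $\epsilon$ is small.

We improve this by De Giorgi iteration, applying Lemma \ref{LAWS} at the level $te^{-R}$. Put
\[
t_k=e^{-R}(\tfrac12+2^{-k-1}),\qquad \D_k=(\tfrac12+2^{-k-2})\D,\qquad m_k=|\{P<t_k\}\cap\D_k| .
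\]
Let $F$ fall from $1$ to $0$ between $t_{k+1}$ and $t_k$, and let $\chi\in C_c^\infty(\D_k)$ equal $1$ on $\D_{k+1}$. Since $L^{4/3}\subset H^{-1}$,
\[
\|\dbar(\chi v_1)-\partial(\chi v_2)\|_{H^{-1}(\C)}\le C^{k+1}(m_k^{3/4}+\epsilon^{1/4}).
\]
The symbols of $\partial$ and $\dbar$ have equal modulus. By Plancherel's theorem, with the low frequencies bounded by $\|\chi v_2\|_1$, the difference $\|\chi v_2\|_2-\|\chi v_1\|_2$ obeys the same bound. Both norms are at most $C^{k+1}m_k^{1/2}$, so
\[
m_{k+1}\le\|\chi v_2\|_2^2-\|\chi v_1\|_2^2\le C^{k+1}(m_k^{5/4}+\epsilon^{1/4}),
\]
with $C$ independent of $R$. Put $\Lambda=(2C)^4$, and fix $R$ so that $m_0\le\Lambda^{-5}$. By induction, $m_{k+1}\le\Lambda^{-k-6}$ as long as $\epsilon^{1/5}\le\Lambda^{-k-5}$. Hence $|\{P<c_0\}\cap\frac12\D|\le C\epsilon^{1/5}$, where $c_0=e^{-R}/2$.

Finally, apply \eqref{LAW2} with $F=P^{-2}\chi(P)$, where $\chi$ equals $1$ on $[c_0,L/2]$, is supported in $[c_0/2,L]$, and has $\chi^{(j)}=O(P^{-j})$. On $[c_0,L/2]$ we have $4F-PF'=6P^{-2}$ and $2F+PF'=0$. Both expressions are $O(1)$ below $c_0$ and $O(L^{-2})$ above $L/2$. Therefore
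\[
\big\|\dbar(P^{-2}\bar\zeta\,\mathbf 1_{\{P\ge c_0\}})\big\|_{H^{-1}(\frac12\D)}\le C(\epsilon^{1/10}+L^{-2})+L^C\epsilon^{1/4}.
\]
Take $L$ to be a small power of $1/\epsilon$, and solve the $\dbar$-equation on the disc.
\end{proof}

We now fix $A=10+4\log_2(1/c_0)$.

\subsection{Plane discs}

\begin{defn}\label{DEF}
A disc $D$ of radius $w$ is \emph{$\eta$-plane at level $t>0$} if:
\begin{enumerate}
\item[(i)] $\avg_D|P\zeta-c|\le\eta t$ for some $c\in\C$ with $|c|=t$;
\item[(ii)] there are finitely many disjoint closed discs $D_i$, of radii $\rho_i$ with $\sum\rho_i\le\eta w$, such that $P\le Ct$ on $D\setminus\bigcup D_i$ and $\int_{D_i}P\le Ct\rho_i^2$.
\end{enumerate}
\end{defn}

\begin{prop}\label{LOCAL}
There is $b'>0$ with the following property. Let $B$ have radius $\rho$, where $h^{1/2}\le\rho\le\epsilon^2$ and $\epsilon\le(\log\lambda)^{-4/a}$, and suppose that $\mu(20B)\le\epsilon^2\rho$. Then there is a set $Z$ with
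\[
\int_ZP\le\epsilon^{b'}\int_{20B}P+Ch\rho^2
\]
such that every disc of radius $\epsilon^{a/5}\rho$ centered in $B$ is either contained in $Z$ or $\epsilon^{b'}$-plane.
\end{prop}

\begin{proof}
Call $x\in3B$ \emph{good} if $\mu(D(x,\varrho))\le\epsilon\varrho$ for all $h\le\varrho\le10\rho$. By Vitali's lemma, the $h$-neighborhood of the remaining points is covered by finitely many \emph{bad discs}, of radii at least $h$ and total radius at most $10\epsilon\rho$. If $u^2\le h$ at all good points, then \eqref{ELL} and Lemma \ref{REL} allow us to take $Z=2B$.

Suppose instead that $u(x)^2>h$ at a good point $x$. By Lemma \ref{FAT}, $P\ge h/8$ on most of $D(x,\varrho)$ for $C_1h\le\varrho\le2C_1h$. Lemma \ref{HOL}, applied to $D(x,4\varrho)$, doubles the radius in this statement at the cost of a factor $c_0$ in the level. After at most $\log_2\lambda$ steps we find that $P\ge h^{A/2}$ on all but a proportion $O(\epsilon^{2a})$ of $D(x,5\rho)$. So the median of $P$ on $B$ lies in $[h^{A/2},C\lambda^2]$. We rescale $u$ to make it $1$.

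Lemma \ref{HOL} on $10B$ now gives a holomorphic $f$ on $5B$. It satisfies $|f|\le C_2$ on $\frac92B$, for some constant $C_2\ge1$, and $|f|\ge\frac12$ somewhere in $B$. Put $\ell=(2C_2)^{-1/2}$ and
\[
\tau=\max(P,c_0\ell)^{-2}\bar\zeta .
\]
Then $\avg_{5B}|\tau-f|^2\le C\epsilon^{2a}$.

\emph{Descent to the wavelength scale.} For good $x$ let $E(\varrho)^2=\avg_{D(x,\varrho)}|\tau-f|^2$, so that $E(\rho)\le C\epsilon^a$. Suppose that $E(\varrho)\le\frac12$ and $\varrho\ge C_1h$. Then $|\tau|\le2C_2$, hence $P\ge\ell$, on half of $D(x,\varrho)$. Lemma \ref{HOL} on $D(x,2\varrho)$ at level $\ell$ gives a holomorphic $f_\varrho$ with $\avg_{D(x,\varrho)}|\tau-f_\varrho|^2\le C\epsilon^{2a}$. Means of $|f_\varrho-f|^2$ over concentric discs increase with the radius, so
\[
E(\varrho/2)\le E(\varrho)+C\epsilon^a .
\]
Thus $E(\varrho)\le C\epsilon^a\log\lambda$ at a radius $\varrho\asymp h$. By Lemma \ref{FAT}, if $u(x)^2\ge1$ then $|\tau|\le C|u(x)|^{-4}$ on most of that disc. We conclude that
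\begin{equation}\label{PTW}
|f(x)|\le C|u(x)|^{-4}+\epsilon^{a/2}\qquad\text{at every good }x.
\end{equation}

\emph{Conclusion.} By Jensen's formula and factorization of the zeros, the set $\{|f|\le\epsilon^{a/10}\}\cap3B$ is covered by $O(1)$ discs of radius $\epsilon^{c}\rho$, where $0<c<a/10$. Let $Z$ be the union of their doubles. Lemma \ref{REL} gives the required bound for $\int_ZP$.

Let $D$ be a disc as in the statement that is not contained in $Z$. On $3D$ we have $f=f_0(1+O(\epsilon^{a/10}))$, with a constant $|f_0|\ge\epsilon^{a/10}$. Put $t=|f_0|^{-1/2}$. By \eqref{PTW} and \eqref{ELL}, $P\le Ct$ on $2D$ outside the bad discs. Repeatedly replace two intersecting bad discs by a disc containing both, with radius the sum of theirs. This produces disjoint discs, and those that meet $D$ have $P\le Ct$ on their boundaries. Lemma \ref{REL} then gives (ii).

Also $\avg_D|\tau/f_0-1|^2\le C\epsilon^{a/5}$. So outside a subset of $D$ of relative area $\epsilon^{a/10}$ we have $|P\zeta-c|\le C\epsilon^{a/20}t$, where $c=t\bar f_0/|f_0|$. By (ii), the integral of $P$ over that subset is at most $C\epsilon^{a/10}t|D|$. This proves (i).
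\end{proof}

\begin{proof}[Proof of Theorem \ref{PLANE}]
Define $\rho$ and $\epsilon=\rho^{1/4}$ by $r=\epsilon^{a/5}\rho$. By \eqref{TOTAL}, $\mu(M)\le\rho^{-1/4}$. Cover the chart by discs $B$ of radius $\rho$ such that the $20B$ have bounded overlap. Those with $\mu(20B)>\epsilon^2\rho$ have total area $O(\rho^{1/4})$. Apply Proposition \ref{LOCAL} to the others, and put $\eta=\epsilon^{b'/2}$.

By Chebyshev's inequality, outside a set of $x$ of area $O(\eta)$, either $\avg_{D(x,r)}P\le\eta$, or $D(x,r)$ is $\eta^2$-plane at a level at most $1/\eta$. In both cases $\avg|P\zeta-c|\le\eta$ for some $c$.
\end{proof}

\section{Non-concentration at polynomial scales}\label{NONC}

From now on the flow is Anosov, and $\nu$ is the measure of Lemma \ref{INV}.

\begin{prop}\label{SPREAD}
There is $\kappa\in(0,\frac12)$ with the following property. For each sufficiently small $\gamma>0$ there is $c>0$ such that, for large $\lambda$, every union $H$ of at most $\rho^{-1-\kappa}$ balls of radius $\rho=h^\gamma$ satisfies $\nu(\pi^{-1}H)\le1-c$.
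\end{prop}

\begin{proof}
Otherwise $\nu(\pi^{-1}H)\to1$ along a sequence, and we may assume that $\nu$ converges weakly to some $\nu_\infty$. By invariance, all vectors outside a set of $\nu$-measure $o(1)$ generate a unit geodesic segment with at least half its length in $H$.

Take a maximal family of $J$ such segments whose sets of tangent lines are pairwise $\rho^{1/2}$-separated. Their $\rho$-neighborhoods intersect pairwise in area $O(\rho^{3/2})$. Each has area at least $c\rho$ inside the $\rho$-neighborhood of $H$, which has area $O(\rho^{1-\kappa})$. By Cauchy--Schwarz,
\[
(J\rho)^2\le C\rho^{1-\kappa}(J\rho+J^2\rho^{3/2}),
\]
so $J\le C\rho^{-\kappa}$. Thus all but $o(1)$ of $\nu$ lies within $C\rho^{1/2}$ of $C\rho^{-\kappa}$ orbit segments of bounded length.

Let $m=\lfloor\kappa_1\log(1/\rho)\rfloor$, where $\kappa_1>0$ is so small that $\|dG^j\|\le\rho^{-1/4}$ for $0\le j\le m$. Fix $\kappa<\min(\frac12,\beta\kappa_1/4)$, with $\beta$ as in (F3).

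Divide $M$ into $N_0$ cells of diameter less than $d_0/2$ whose boundaries are $\pi_*\nu_\infty$-null. Choose $\theta>0$ with $N_0^\theta\le e^{\beta/4}$. For a small $d>0$, let $\{\chi_i\}$ be a smooth partition of unity that agrees with the indicators of the cells outside the $d$-neighborhood of their boundaries. Let $\Gamma$ be the $2d$-neighborhood. For a word $\mathbf i$ of length $m$ put
\[
a_{\mathbf i}=\prod_{j<m}\chi_{i_j}\circ\pi\circ G^j,\qquad A_{\mathbf i}=U^{-m}\,U\chi_{i_{m-1}}\cdots U\chi_{i_0}.
\]

All but $o(1)$ of $\nu$ is carried by $C_d\rho^{-\kappa}$ sets whose images under $G^j$, $0\le j<m$, have diameter less than $d$. If such a set contains a vector that visits $\Gamma$ at most $\theta m$ times, then at most $N_0^{\theta m}$ of the $a_{\mathbf i}$ are not identically zero on it. By invariance and Markov's inequality, there is therefore a set $\mathcal W$ of at most $e^{\beta m/2}$ words such that $a_{\mathcal W}=\sum_{\mathcal W}a_{\mathbf i}$ satisfies
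\[
0\le a_{\mathcal W}\le1,\qquad \nu(\{a_{\mathcal W}\neq1\})\le\theta^{-1}\nu(\pi^{-1}\Gamma)+o(1).
\]

For small $\gamma$ the time $m$ is a small multiple of $\log\lambda$, so Egorov's theorem applies \cite[Chapter 11]{Zw}. On compact energy ranges, $A_{\mathcal W}=\sum_{\mathcal W}A_{\mathbf i}$ preserves energy localization and equals $\Op_h(a_{\mathcal W})+O(h^{1/2})$, where $\|a_{\mathcal W}\|_{C^N}=O(h^{-C\gamma})$. So it has norm at most $1+o(1)$ there, and Lemma \ref{INV} gives
\[
\|u-A_{\mathcal W}u\|^2\le\theta^{-1}\nu(\pi^{-1}\Gamma)+o(1).
\]

Fix an integer $k>4C_0/(\beta\kappa_1\gamma)$. Since $Uu$ is a unimodular multiple of $u$, telescoping and (F3) give
\[
1-2k\|u-A_{\mathcal W}u\|-o(1)\le\|(U^mA_{\mathcal W})^ku\|\le e^{\beta km/2}h^{-C_0}e^{-\beta km}=o(1).
\]
Neither $k$ nor $\theta$ depends on $d$, and $\limsup\nu(\pi^{-1}\Gamma)\to0$ as $d\to0$. This is a contradiction.
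\end{proof}

\section{Superlinear growth: Proof of Theorem \ref{MAIN}}

We use the scales
\begin{gather*}
\rho=h^\gamma,\qquad \epsilon=\rho^{\kappa/4},\qquad w=\epsilon^{a/5}\rho,\\
s\asymp w^{18/b},\qquad r_1=s^{30/b},\qquad r\asymp r_1^{A_1},
\end{gather*}
where $w/20s$ and $s/r$ are integers and $A_1$ is a large constant depending only on $(M,g)$. Each scale is $h^{O(\gamma)}$. Fix $\gamma$ so small that Proposition \ref{SPREAD} applies, that $r\ge h^{1/2}$, and that the errors in \eqref{LINK} are $O(r^{10})$ for test functions varying on scales at least $r$. Put $\delta=\gamma\kappa/10$.

Suppose, for a contradiction, that $\ncal(u)\le\lambda^{1+\delta}$ along a sequence $\lambda\to\infty$.

Let $\varrho\in\{s,r_1,r\}$ and take a grid of $\varrho$-squares in a chart. By Theorem \ref{PLANE}, all the squares except a family of total area $O(\varrho^b)$ are \emph{regular}, meaning that $\avg_{20Q}|P\zeta-c_Q|\le C\varrho^b$ for some $c_Q$. Write $c_Q=|c_Q|\zeta_Q$ with $|\zeta_Q|=1$, and let $e_Q$ be the direction corresponding to $\zeta_Q$. We have $P|\zeta-\zeta_Q|\le2|P\zeta-c_Q|$ and $\sin^2\angle(\nabla u,e_Q)=\frac14|\zeta-\zeta_Q|^2$. So \eqref{LINK} gives
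\begin{equation}\label{ONE}
\int_{\pi^{-1}(10Q)}\sin^2\angle(\xi,e_Q)\,d\nu\le C\varrho^{2+b}\qquad\text{for regular }Q.
\end{equation}

\subsection{A plane disc and its geodesics}
Cover $M$ by discs $B$ of radius $\rho$ such that the $\frac12B$ still cover and the $20B$ have bounded overlap. By \eqref{TOTAL}, $\mu(M)\le\rho^{-\kappa/5}$. So only $o(\rho^{-1-\kappa})$ of the discs have $\mu(20B)>\epsilon^2\rho$. By Proposition \ref{SPREAD} and \eqref{LINK}, the others carry a fixed proportion of $\int P$. The sets $Z$ of Proposition \ref{LOCAL} carry $o(1)$ in total. Hence some disc $D$ of radius $w$ is $\eta$-plane at a level $t$, with
\[
\eta=o(1),\qquad c\le t\le Cw^{-2}.
\]
Translate and rotate the coordinate $z=x+iy$ so that $D$ is centered at $0$ and $\avg_D|P\zeta-t|\le\eta t$.

Let $I=[-w/20,w/20]$ and $R=I\times[-w/4,w/4]$. Let $\gcal$ be the set of geodesic arcs that cross $\{0\}\times[-w/2,w/2]$ from left to right with slope at most $1$ in modulus. We regard them as graphs $y=Y(x)$ over $2I$; they satisfy $|Y''|\le C$. Every rightward geodesic passing near $R$ with slope at most $\frac12$ belongs to $\gcal$.

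By invariance, $\nu$ is on these arcs the product of arc length with a measure $\ff$ on $\gcal$. The \emph{flux} through a set is the $\ff$-measure of the arcs that meet it. By \eqref{LINK}, the flux through a disc $D'$ that meets $R$ and has radius $\varrho\in[r,w/100]$ is at most $C\varrho^{-1}\int_{3D'}P+O(r^9)$.

Call $Y\in\gcal$ \emph{clear} if $|Y(0)|\le w/10$ and, over $I$, it avoids $100D_i$ for every disc $D_i$ of Definition \ref{DEF} with $\rho_i\ge r$. Over $I$, clear arcs stay in $|y|\le w/5$.

\begin{lem}\label{CLEAR}
The clear arcs have $\ff$-measure at least $ctw$. A disc of radius $10r$ centered at a point of a clear arc over $I$ has flux at most $Ctr$.
\end{lem}

\begin{proof}
By Definition \ref{DEF}(i), \eqref{LINK} and flip invariance, the rightward vectors of slope at most $\frac12$ over $\frac1{100}D$ have $\nu$-measure at least $ctw^2$. So $\ff\{|Y(0)|\le w/10\}\ge ctw$.

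If $300D_i$ meets some $D_j$ with $\rho_j\ge10^3\rho_i$, then $100D_i\subset100D_j$ and we may ignore $D_i$. For the remaining discs with $100D_i\cap R\ne\emptyset$, Definition \ref{DEF}(ii) and disjointness give $\int_{300D_i}P\le Ct\rho_i^2$. So the arcs that fail the avoidance condition have measure at most $Ct\sum\rho_i=o(tw)$.

Finally, a disc of radius $30r$ centered on a clear arc meets only discs $D_i$ with $\rho_i<r$. The integral of $P$ over it is therefore at most $Ctr^2$.
\end{proof}

\subsection{Clear geodesics are rarely crossed}
Let $\cro(Y)$ be the $\ff$-measure of the other arcs of $\gcal$ that meet $Y$ over $I$.

\begin{lem}\label{CROSS}
All but a proportion $o(1)$ of the clear arcs satisfy $\cro(Y)\le r^{b/4}$.
\end{lem}

\begin{proof}
Put $\theta=r^{b/3}$ and let $Y$ be clear. An arc meeting $Y$ at angle at most $2\theta$ stays within $r$ of it over a subinterval of $I$ of length $cr/\theta$. By Lemma \ref{CLEAR},
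\[
\int_I\ff\{Y_1:|Y_1(x)-Y(x)|\le r\}\,dx\le Ctr .
\]
So these arcs contribute at most $Ct\theta$ to $\cro(Y)$.

To count pairs meeting at a larger angle, sum over the $r$-squares $Q$ met by clear arcs. Each has flux at most $Ctr$, so the irregular ones contribute at most $Ct^2r^b$ in total. If the crossing is in a regular square, then one of the two arcs makes an angle at least $\theta/2$ with $e_Q$ throughout $3Q$. By \eqref{ONE}, such arcs have flux at most $Cr^{1+b}\theta^{-2}$ through $Q$. There are at most $r^{-2}$ squares, so the regular ones contribute at most $Ctr^b\theta^{-2}$.

The integral of $\cro$ over the clear arcs is thus at most $Ct^2r^{b/3}$. Apply Markov's inequality.
\end{proof}

Define $S(x,y)=\ff\{Y\in\gcal:Y(x)<y\}$. Along an arc this function changes only through crossings:
\begin{equation}\label{STREAM}
|S(x_1,Y(x_1))-S(x_0,Y(x_0))|\le\cro(Y),\qquad x_0,x_1\in I .
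\end{equation}

\subsection{A nearly smooth wave front}
Divide $R$ into $s$-squares, and these into $r$-squares.

\begin{lem}\label{LIN}
Outside a union of $r$-squares of total area $o(w^2)$, every $(x,y)\in R$ satisfies
\begin{equation}\label{LINEAR}
|S(x,y')-S(x,y)-j_Q(y'-y)|\le s^{b/6}|y'-y|+Ctr\qquad\text{for }|y'-y|\le s .
\end{equation}
Here $j_Q\asymp t$ depends only on the $s$-square $Q$ containing $(x,y)$.
\end{lem}

\begin{proof}
Let $k_r\ge0$ be a mollifier supported in a disc of radius $r$. Put $S_r=k_r*S$ and $j=\partial_yS_r$. Then $j=k_r*\pi_*(\psi\nu)$, where $\psi(\xi)$ is the flip-even part of $dx(\xi)\mathbf 1_\gcal(\xi)$.

By Definition \ref{DEF}(i), all but a proportion $o(1)$ of the $s$-squares are regular and have $|c_Q-t|\le t/100$. For such a square $e_Q$ is nearly horizontal, so over $10Q$
\[
\psi(\xi)=\psi_Q+O\big(|\sin\angle(\xi,e_Q)|+s\big),\qquad \psi_Q\asymp1 .
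\]
Also $|P-|c_Q||\le|P\zeta-c_Q|$. By \eqref{LINK}, \eqref{ONE} and Cauchy--Schwarz, there is $j_Q\asymp t$ with
\[
\avg_{5Q}|j-j_Q|\le C\big(s^b+ts+(ts^b)^{1/2}\big)\le s^{b/3}.
\]
Apply the Hardy--Littlewood maximal inequality on vertical lines. For all $(x_*,y_*)\in Q$ outside a set of relative area $O(s^{b/6})$,
\[
|S_r(x_*,y')-S_r(x_*,y_*)-j_Q(y'-y_*)|\le s^{b/6}|y'-y_*|\qquad\text{for }|y'-y_*|\le2s .
\]
All arcs have slope at most $2$. So if $|x-x_*|\le r$, then $S(x,y')$ lies between the two values $S_r(x_*,y'\pm10r)$. Hence \eqref{LINEAR} holds throughout every $r$-square that contains such a point $(x_*,y_*)$.
\end{proof}

By Lemma \ref{CLEAR}, the clear arcs put $\ff\otimes dx$-measure at most $Ctr^2$ on each $r$-square. They therefore put $o(tw^2)$ on the exceptional set of Lemma \ref{LIN}. By Fubini's theorem and Lemma \ref{CROSS}, there are $x_0,x_1\in I$ with $x_1-x_0\ge w/20$ such that half of the clear arcs have $\cro\le r^{b/4}$ and satisfy \eqref{LINEAR} over both $x_0$ and $x_1$.

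Among these, choose a family $\fcal$ whose members all pass through the same $s$-square $Q_0$ over $x_0$, and the same $s$-square $Q_1$ over $x_1$. By the pigeonhole principle we can arrange that $\ff(\fcal)\ge s^2$.

For two arcs of $\fcal$, let $\Delta_i$ be the difference of their heights over $x_i$. By \eqref{STREAM} and \eqref{LINEAR},
\begin{equation}\label{AFF}
\Delta_1=\alpha\Delta_0+O\big(s^{b/6}|\Delta_0|+r^{b/4}\big),\qquad \alpha=j_{Q_0}/j_{Q_1}\asymp1 .
\end{equation}
Let $\Phi(y_0,y_1)\in SM$ be the initial vector of the geodesic from $(x_0,y_0)$ to $(x_1,y_1)$. Then $\|\Phi\|_{C^2}\le Cw^{-2}$. Put $V=\partial_{y_0}\Phi+\alpha\,\partial_{y_1}\Phi$, evaluated at one arc of $\fcal$. Since $s^{b/6}\asymp w^3$, \eqref{AFF} shows that in smooth coordinates the initial vectors $\xi,\xi'$ of any two arcs of $\fcal$ satisfy
\begin{equation}\label{FRONT}
\xi-\xi'=\Delta_0\,(V+o(1))+O(r^{b/5}).
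\end{equation}

We have $d\pi(V)=\partial_y$, which is bounded and uniformly transverse to the arcs. So in the Anosov splitting $V=V^u+V^0+V^s$ we have $|V^0|\le C$ and $|V^u|+|V^s|\ge c$. Since $\nu$ is flip invariant, we may reverse the arcs if necessary and assume that $|V^u|\ge c|V|\ge c'$.

\subsection{Spreading the front}
By (F1) there are $C^1$ coordinates $(x^u,x^0,x^s)$, on a neighborhood of fixed size of these initial vectors, in which the flow is translation in $x^0$ and the $x^s$-lines are strong stable leaves. The differential $dx^u$ annihilates the stable and flow directions. Hence \eqref{FRONT} gives
\begin{equation}\label{UNST}
|x^u(\xi)-x^u(\xi')|\ge c|\Delta_0|-Cr',\qquad r':=r^{b/5}.
\end{equation}

Let $\nu_0\le\nu$ be the part of $\nu$ carried by the arcs of $\fcal$ during a time $cw$ from their initial vectors. Its mass is at least $s^4$. By \eqref{UNST} and Lemma \ref{CLEAR}, its projection to the $(x^u,x^0)$-plane gives mass at most $Ctr'^2$ to each $r'$-square.

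Let $\Omega\subset SM$ be the union, over the charts, of two sets: the vectors over irregular $r_1$-squares, and the vectors over regular $r_1$-squares $Q$ with $|\sin\angle(\xi,e_Q)|\le r_1^{b/3}$. Recall that $r_1^{b/3}=s^{10}$. By \eqref{ONE},
\[
\nu(SM\setminus\Omega)\le Cs^{10}.
\]
By construction, the $r_1$-neighborhood $\Omega'$ of $\Omega$ has Liouville volume at most $Cs^{10}$.

Choose $T=C\log(1/r_1)$ so that $G^T$ contracts local strong stable leaves to diameter at most $r_1/2$. Since $\nu$ is invariant, $E=G^{-T}\Omega$ satisfies $\nu_0(E)\ge s^4/2$. So the projection of $E\cap\operatorname{supp}\nu_0$ meets at least $cs^4/(tr'^2)$ squares of side $r'$. Let $E'$ be the set of all points of the coordinate neighborhood that lie over these squares. Its Liouville volume is at least $cs^4/t\ge s^5$.

Every point of $E'$ is within $Cr'$ of the local strong stable leaf of a point of $E$. For $A_1$ large we have $Cr'\|dG^T\|\le r_1/2$, and so $G^TE'\subset\Omega'$. The flow preserves volume, so $s^5\le Cs^{10}$. This is false for large $\lambda$, and Theorem \ref{MAIN} is proved. \qed

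\end{document}
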